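# Non-linear fundamental groups of moduli spaces of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every degree at least four, the fundamental group of the moduli stack of polarized K3 surfaces has no faithful finite-dimensional representation over any field. It remains non-linear after killing the $b$-th powers of the meridians of the discriminant, for any $b\geq2$. Both statements follow from a criterion for complements of Heegner divisors. The criterion also applies to any single Heegner divisor at large level, provided that the variety has dimension at least three and rational rank two.

## Introduction

The fundamental groups of the first moduli spaces one meets are linear. This is clear for principally polarized abelian varieties. It is a theorem of Bigelow [3] and Krammer [13] for braid groups, of Cohen and Wales [7] and Digne [8] for the discriminant complements of simple singularities, and of Bigelow and Budney [4] and Korkmaz [12] for curves of genus two. For curves of higher genus, it is a long-standing open problem.

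Our work concerns the same question for K3 surfaces. Let $\mathcal M_{2d}$ be the moduli stack of complex K3 surfaces with a primitive ample line bundle of degree $2d$. By the Torelli theorem, it is the complement of a divisor in an arithmetic quotient of a symmetric domain. The action on cohomology therefore maps $\pi_1(\mathcal M_{2d})$ onto an arithmetic group, with kernel generated by meridians.

Kernels of this kind have been studied in several settings. Carlson and Toledo [6] prove that they are large for most families of hypersurfaces, by constructing further linear representations. Allcock, Carlson and Toledo [2] show that the group attached to cubic surfaces is not a lattice in a Lie group. Allcock [1] studies the asphericity of such complements, including those coming from K3 surfaces. We know of no published result deciding the linearity of $\pi_1(\mathcal M_{2d})$ in any degree. We decide it in all degrees but one.

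**Theorem A** (Corollary 4.3). *For every $d\geq2$, the group $\pi_1(\mathcal M_{2d})$ is not linear over any field. The same holds for its quotient by the $b$-th powers of all meridians, for every $b\geq2$.*

The bound on $b$ is optimal, since the quotient for $b=1$ is arithmetic. The case $d=1$ is not settled here (see Remark 4.4).

Theorem A is a case of a general criterion, Theorem 3.4, for complements of Heegner divisors. Here is a second consequence.

**Theorem B** (Corollary 4.5). *Let $\Lambda$ be a lattice of signature $(2,n)$, $n\geq3$, containing a totally isotropic sublattice of rank two. Let $\Omega$ be its period domain and let $\delta\in\Lambda$ have negative square. For every principal congruence subgroup $\Gamma$ of large enough level, the complement in $[\Omega/\Gamma]$ of the image of $\delta^\perp$ has a non-linear fundamental group.*

The proof takes place near a cusp. We find there a meridian $x$ and a translation $t$ such that $\langle x,t^m\rangle$ contains a non-abelian free group for every $m\geq1$. The meridian commutes with a group of isometries whose Zariski closure rescales the direction of $t$. In a linear representation, this forces some $\langle x,t^m\rangle$ to have solvable image.

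Using a Zariski closure to make a free subgroup solvable goes back to the work of Formanek and Procesi [10] on $\mathrm{Aut}(F_n)$. Related arguments are due to Druţu and Sapir [9] and to Mathieu [14]. The convex region of Lemma 3.1 is, for $(-2)$-vectors, the one used by Bridgeland [5]. In his picture, Proposition 3.2 corresponds to the fact that the spherical twist along $\mathcal O_X$ commutes with the automorphisms of a K3 surface $X$.

Section 1 introduces the groups and the condition under which we work. Section 2 contains the algebraic part of the argument and Section 3 the topological part. Theorems A and B are deduced in Section 4.

**Notation.** A group is *linear* if it embeds in $GL_r(\mathbb K)$ for some integer $r$ and some field $\mathbb K$. Lattices are integral and non-degenerate. We denote by $U$ the even unimodular lattice of signature $(1,1)$, and by $L(-1)$ the lattice $L$ with the opposite form. Paths are concatenated from left to right.

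## 1. Arithmetic arrangements

This section fixes the framework. We refer to [11, Chapter 6] for the standard facts on period domains.

### 1.1. The groups $G_b$

Let $\Lambda$ be a lattice of signature $(2,n)$ with $n\geq3$. Let $\Omega$ be one of the two connected components of
$$\{[v]\in\mathbb P(\Lambda\otimes\mathbb C)\mid\langle v,v\rangle=0,\ \langle v,\bar v\rangle>0\}.$$
We denote its stabilizer in $O(\Lambda)$ by $O^+(\Lambda)$, and we fix a subgroup $\Gamma\subset O^+(\Lambda)$ of finite index.

**Definition 1.1.** An *arithmetic arrangement* is a $\Gamma$-stable set $\Delta\subset\Lambda$ of vectors whose squares are negative and take finitely many values. The *mirror* of $\delta\in\Delta$ is $H_\delta=\Omega\cap\delta^\perp$. We write $\Omega^\circ=\Omega\setminus\bigcup_{\delta\in\Delta}H_\delta$.

The mirrors form a locally finite family, so $\Omega^\circ$ is open and connected. Choose a base point $z_0\in\Omega^\circ$. The fundamental group $G$ of the stack $[\Omega^\circ/\Gamma]$ consists of the pairs $(g,p)$, where $g\in\Gamma$ and $p$ is a homotopy class of paths in $\Omega^\circ$ from $z_0$ to $gz_0$. The product is
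$$(g,p)(g',p')=(gg',\,p\cdot gp').$$
There is an exact sequence $1\to\pi_1(\Omega^\circ)\to G\to\Gamma\to1$.

**Definition 1.2.** A *meridian* is an element of $\pi_1(\Omega^\circ)$ freely homotopic to the boundary of a small disc transverse to a mirror at a general point. For an integer $b\geq1$, let $G_b$ be the quotient of $G$ by the subgroup generated by the $b$-th powers of all meridians. We set $G_\infty=G$.

This subgroup is normal, because conjugation in $G$ permutes the meridians. Since $\Omega$ is simply connected, $G_1=\Gamma$.

### 1.2. Coordinates at a cusp

Let $e\in\Lambda$ be a non-zero isotropic vector. The rational quadratic space $N=(e^\perp/\mathbb Ze)\otimes\mathbb Q$ has signature $(1,n-1)$, and we denote its form by a dot. We may write $\Lambda\otimes\mathbb Q=\mathbb Q\oplus N\oplus\mathbb Q$, with $e=(0,0,1)$ and
$$\langle(r,l,s),(r',l',s')\rangle=l\cdot l'-rs'-r's.\tag{1}$$
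The map $z\mapsto[(1,z,z^2/2)]$ identifies $\Omega$ with the tube domain $N_{\mathbb R}+iC$, where $C$ is one component of $\{\omega\in N_{\mathbb R}\mid\omega^2>0\}$.

Two kinds of isometries will be used. For $v\in N$, the isometry
$$t_v(r,l,s)=\left(r,\ l+rv,\ s+l\cdot v+\tfrac12rv^2\right)$$
acts by $z\mapsto z+v$. An isometry $u$ of $N$ preserving $C$ extends by $(r,l,s)\mapsto(r,ul,s)$ and acts by $z\mapsto uz$. We have $ut_vu^{-1}=t_{uv}$.

Let $\delta=(r,l,s)\in\Delta$. Then $r=-\langle\delta,e\rangle$ is an integer, and $H_\delta$ has equation $l\cdot z-s-rz^2/2=0$.

- If $r=0$, we call $H_\delta$ *vertical*. The imaginary parts of its points lie on the *wall* $l^\perp\cap C$.
- If $r\neq0$, the equation of $H_\delta$ reads
$$(z-c_\delta)^2=-R_\delta^2,\qquad c_\delta=\frac lr,\quad R_\delta=\frac{\sqrt{-\langle\delta,\delta\rangle}}{|r|}.\tag{2}$$

The walls are orthogonal to vectors of bounded square in a lattice of $N$, so they are locally finite in $C$. The components of their complement are open convex cones, called *chambers*. They do not depend on the splitting (1).

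### 1.3. Flexible arrangements

For $f,a\in N$, define a skew endomorphism of $N$ by
$$\nu(f,a)(v)=(v\cdot f)\,a-(v\cdot a)\,f.$$

**Definition 1.3.** An *Eichler transformation with centre $f$* is an isometry $\exp\nu(f,a)$, where $f\neq0$, $f^2=f\cdot a=0$ and $a^2\neq0$.

In this situation, the endomorphism $\nu=\nu(f,a)$ satisfies
$$\nu^2(v)=-a^2\,(v\cdot f)\,f\qquad\text{and}\qquad\nu^3=0.\tag{3}$$

**Condition 1.4.** For some non-zero isotropic vector $e\in\Lambda$:

1. at least one mirror is not vertical;
2. some chamber $\mathcal A$ is preserved by two Eichler transformations $u_1,u_2$ with non-proportional centres $f_1,f_2$.

An arrangement satisfying Condition 1.4 is said to be *flexible*.

**Remark 1.5.** A unipotent isometry of $\Lambda\otimes\mathbb Q$ has a power which preserves $\Lambda$, hence a power in $\Gamma$. We may therefore assume that $u_1,u_2\in\Gamma$. For the same reason, the group
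$$A=\{v\in N\mid t_v\in\Gamma\}$$
spans $N$. It is stable under $u_1^{\pm1}$ and $u_2^{\pm1}$. Finally, since $\nu(\lambda f,\lambda^{-1}a)=\nu(f,a)$, we may assume that $f_1\in A$.

## 2. A constraint on linear representations

This section is purely algebraic. We keep two Eichler transformations $u_j=\exp\nu_j$, with $\nu_j=\nu(f_j,a_j)$ and non-proportional centres. We first show that the direction of $f_1$ can be rescaled.

**Lemma 2.1.** *The Lie algebra over $\mathbb Q$ generated by $\nu_1$ and $\nu_2$ contains an element $h$ such that $h(f_1)=f_1$.*

*Proof.* Since $N$ has signature $(1,n-1)$, the number $c=f_1\cdot f_2$ is non-zero. Adding a multiple of $f_j$ to $a_j$ changes neither $\nu_j$ nor $a_j^2$. So we may assume that $a_1$ and $a_2$ are orthogonal to both $f_1$ and $f_2$. For every $a$ orthogonal to $f_1$, we compute
$$[\nu(f_1,a),\nu_2](f_1)=-c\,(a\cdot a_2)\,f_1.\tag{4}$$
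If $a_1\cdot a_2\neq0$, we conclude by taking $a=a_1$.

Assume that $a_1\cdot a_2=0$. Every skew endomorphism $\xi$ satisfies $[\xi,\nu(v,w)]=\nu(\xi v,w)+\nu(v,\xi w)$. Hence
$$[\nu_1,\nu_2]=c\,\nu(a_1,a_2),\qquad[\nu_1,\nu(a_1,a_2)]=-a_1^2\,\nu(f_1,a_2).$$
The Lie algebra thus contains $\nu(f_1,a_2)$, and we apply (4) with $a=a_2$. ∎

**Proposition 2.2.** *Let $A$ be a subgroup of $N$ which spans $N$, contains $f_1$ and satisfies $u_1A=u_2A=A$. Let $P$ be a group, $\tau:A\to P$ a morphism, and $x,\tilde u_1,\tilde u_2$ elements of $P$ such that*
$$\tilde u_j\,\tau(v)\,\tilde u_j^{-1}=\tau(u_jv),\qquad\tilde u_j\,x=x\,\tilde u_j\tag{5}$$
*for all $v\in A$ and $j=1,2$. Then, for every representation $\rho:P\to GL_r(\mathbb K)$ over a field, there is an integer $m\geq1$ such that $\rho(\langle x,\tau(mf_1)\rangle)$ is solvable.*

*Proof.* We may assume that $\mathbb K$ is algebraically closed.

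**1. A unipotent subgroup.** Put the commuting matrices $\rho\tau(v)$ simultaneously in triangular form. Let $X$ be the finite set of characters $A\to\mathbb K^\times$ appearing on the diagonal. By (5), $u_1$ and $u_2$ permute $X$. The subgroup
$$A_0=\bigcap_{\chi\in X}\ker\chi$$
is therefore stable under $u_1^{\pm1}$ and $u_2^{\pm1}$, and it acts by unipotent matrices.

Choose $k\geq1$ such that $u_1^k$ fixes every element of $X$. Then $(u_1^k-1)A\subset A_0$. By (3), for $v\in A$,
$$(u_1^k-1)^2v=-k^2a_1^2\,(v\cdot f_1)\,f_1.$$
Taking $v$ with $v\cdot f_1\neq0$, we obtain $mf_1\in A_0$ for some integer $m\geq1$.

If $\mathbb K$ has characteristic $p>0$, then $\rho\tau(mf_1)$ becomes trivial after multiplying $m$ by a power of $p$, and we are done. From now on, $\mathbb K$ has characteristic zero.

**2. Invariant polynomials.** Let $W=A_0\otimes_{\mathbb Z}\mathbb K\subset N\otimes_{\mathbb Q}\mathbb K$. This subspace contains $f_1$. It is stable under $u_j$, hence under $\nu_j=\log u_j$.

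The map $v\mapsto\log\rho\tau(v)$ is additive on $A_0$. It extends to a linear map $L$ from $W$ to a space of commuting nilpotent matrices. Then $E(v)=\exp L(v)$ is polynomial in $v\in W$, and
$$\rho(\tilde u_j)\,E(v)\,\rho(\tilde u_j)^{-1}=E(u_jv).$$

Let $w$ be an element of the free group on two letters, and consider the polynomial
$$F_w(v)=\operatorname{tr}\,w\big(\rho(x),E(v)\big),\qquad v\in W.$$
Since $\tilde u_j$ commutes with $x$, we have $F_w(u_jv)=F_w(v)$. The polynomial $s\mapsto F_w(\exp(s\nu_j)v)$ is thus constant on $\mathbb Z$, hence constant.

The endomorphisms $\xi$ of $W$ such that $(dF_w)_v(\xi v)=0$ for all $v$ form a Lie algebra. We have just seen that it contains $\nu_1$ and $\nu_2$, so it contains the element $h$ of Lemma 2.1. Evaluating at $v=sf_1$ gives $s\frac{d}{ds}F_w(sf_1)=0$. Therefore
$$F_w(mf_1)=F_w(0).\tag{6}$$

**3. Conclusion.** Let $Q$ be the normal closure of $\rho\tau(mf_1)$ in $\rho(\langle x,\tau(mf_1)\rangle)$. Each element of $Q$ is given by a word $w$ with exponent sum zero in the first letter. For such a word $F_w(0)=r$, so by (6) every element of $Q$ has trace $r$.

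Applying this to all powers of an element of $Q$, we see that this element is unipotent. By Kolchin's theorem, $Q$ is nilpotent. The quotient by $Q$ is cyclic, which gives the result. ∎

## 3. Non-linearity for flexible arrangements

We now realize the relations (5) in $G$, and we show that the subgroups appearing in Proposition 2.2 are not solvable.

**Throughout this section, $\Delta$ is flexible, and $e,\mathcal A,u_j,f_j,A$ are as in Condition 1.4 and Remark 1.5.**

### 3.1. A mirror of maximal radius

In (2), the numerator of $R_\delta$ takes finitely many values and the denominator is a positive integer. Hence some non-vertical mirror $H_0$ has maximal radius $R$. Its centre is rational. Changing the splitting (1) by a translation, we may assume that
$$H_0=\{z\in\Omega\mid z^2=-R^2\}.$$
We make this choice of splitting before applying Remark 1.5. Set
$$T=\{B+i\omega\mid B\in N_{\mathbb R},\ \omega\in\mathcal A,\ \omega^2>R^2\},\qquad S=\{\omega\in\mathcal A\mid\omega^2=R^2\}.$$
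The set $T$ is convex, because $\omega\mapsto\sqrt{\omega^2}$ is concave on $C$. The set $S$ is path-connected.

**Lemma 3.1.** *No mirror meets $T$, and $H_0$ is the only mirror which meets $iS$.*

*Proof.* Let $z=B+i\omega$ lie on $H_\delta$, with $\omega\in\mathcal A$ and $\omega^2\geq R^2$. Since $\omega$ lies on no wall, $H_\delta$ is not vertical. The imaginary and real parts of (2) are
$$(B-c_\delta)\cdot\omega=0,\qquad\omega^2=R_\delta^2+(B-c_\delta)^2.$$
The form is negative definite on $\omega^\perp$, and $R_\delta\leq R$. Hence $\omega^2=R^2$, $R_\delta=R$ and $B=c_\delta$. In particular $z\notin T$. If moreover $B=0$, then $H_\delta=H_0$. ∎

### 3.2. The relations

Fix $\omega_0\in S$ and take $z_0=2i\omega_0\in T$ as base point. If $g\in\Gamma$ preserves $T$, let $\tilde g=(g,p)\in G$, where $p$ is any path in $T$ from $z_0$ to $gz_0$. As $T$ is convex and contained in $\Omega^\circ$, the assignment $g\mapsto\tilde g$ is a well-defined morphism. This gives elements $\tilde u_1,\tilde u_2$ of $G$ and a morphism
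$$\tau:A\to G,\qquad\tau(v)=\tilde t_v.$$

For $j=1,2$, choose a path $\omega_j:[0,1]\to S$ from $\omega_0$ to $u_j\omega_0$. Let $K\subset S$ be the union of the images of these two paths. The union of the mirrors other than $H_0$ is closed, and by Lemma 3.1 it misses the compact set $iK$. So there is $\varepsilon\in(0,1)$ such that
$$\lambda\omega\in\Omega^\circ\qquad\text{for all }\omega\in K\text{ and }0<|\lambda-i|\leq\varepsilon.\tag{7}$$
Here we use that $\lambda\omega$ lies on $H_0$ only if $\lambda^2=-1$.

Let $\lambda:[0,1]\to\mathbb C$ be the loop which descends the imaginary axis from $2i$ to $(1+\varepsilon)i$, runs once around the circle $|\lambda-i|=\varepsilon$, and returns to $2i$ along the axis. The loop $\theta\mapsto\lambda(\theta)\omega_0$ defines a meridian $x\in G$ of $H_0$. It does not change if $\varepsilon$ is decreased.

**Proposition 3.2.** *The morphism $\tau$ and the elements $x,\tilde u_1,\tilde u_2$ satisfy the relations (5).*

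*Proof.* The first relation is the image of $u_jt_vu_j^{-1}=t_{u_jv}$ under $g\mapsto\tilde g$.

For the second one, consider the square
$$(\theta,s)\longmapsto\lambda(\theta)\,\omega_j(s).$$
It lies in $\Omega^\circ$: this follows from (7) on the circular part of $\lambda$, and from Lemma 3.1 on the straight parts. Its sides $s=0$ and $s=1$ are the loops $x$ and $u_jx$. Its two other sides are both equal to the path $p_j(s)=2i\omega_j(s)$, which lies in $T$. Hence $\tilde u_j=(u_j,p_j)$ and $x\cdot p_j\simeq p_j\cdot u_jx$. This is the equality $x\tilde u_j=\tilde u_jx$. ∎

### 3.3. Free subgroups

We write $f=f_1$. To control the subgroups $\langle x,\tau(mf)\rangle$, we map $\Omega^\circ$ to a thrice-punctured sphere.

**Proposition 3.3.** *For all $m\geq1$ and $b\in\{2,3,\ldots,\infty\}$, the image of $\langle x,\tau(mf)\rangle$ in $G_b$ contains a non-abelian free group.*

*Proof.* Since $G_\infty$ surjects onto $G_2$, we may assume that $b$ is finite.

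A non-zero isotropic vector is orthogonal to no vector of $C$, so $f\cdot z$ does not vanish on $\Omega$. Define holomorphic functions on $\Omega$ by
$$\varphi(z)=\frac{z^2+R^2}{2\,f\cdot z},\qquad\psi(z)=\exp\big(2\pi i\,\varphi(z)\big).$$
Since $f^2=0$, we have $\varphi(z+f)=\varphi(z)+1$. For $k\in\mathbb Z$, the fibre $\varphi^{-1}(k)$ is $t_f^kH_0$. This is a mirror, because $t_f\in\Gamma$. Hence $\psi$ is invariant under $t_f$ and maps $\Omega^\circ$ to $\mathbb C\setminus\{0,1\}$.

Let $G'\subset G$ be the preimage of $\langle t_f\rangle\subset\Gamma$. The formula $(g,p)\mapsto[\psi\circ p]$ defines a morphism from $G'$ to the group $\pi_1(\mathbb C\setminus\{0,1\})$, which is free on loops $\gamma_0$ around $0$ and $\gamma_1$ around $1$. Passing to a quotient, we get a morphism
$$\Psi:G'\longrightarrow\langle\gamma_0,\gamma_1\mid\gamma_1^b\rangle=\mathbb Z*\mathbb Z/b.$$

The function $\psi$ is holomorphic and nowhere zero on the whole of $\Omega$. It therefore sends every meridian to a conjugate of a power of $\gamma_1$. Thus $\Psi$ factors through the image of $G'$ in $G_b$. It suffices to find a non-abelian free subgroup in
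$$J=\langle\Psi(x),\Psi(\tau(mf))\rangle.$$

The function
$$\lambda\longmapsto\varphi(\lambda\omega_0)=\frac{R^2(\lambda^2+1)}{2\lambda\,(f\cdot\omega_0)}$$
has a simple zero at $i$. So $\Psi(x)$ is conjugate to $\gamma_1^{\pm1}$ and has order $b$. Along a path representing $\tau(mf)$, the function $\varphi$ increases by $m$. So $\Psi(\tau(mf))$ has exponent sum $m$ in $\gamma_0$.

By Kurosh's theorem, $J$ is the free product of a free group and of finite cyclic groups. The free factor is non-trivial, since $J$ maps non-trivially to $\mathbb Z$. Some finite factor is non-trivial, since $J$ has torsion. Hence $J$ contains $\mathbb Z*\mathbb Z/b'$ for some $b'\geq2$, and this group contains a free group of rank two. ∎

We can now state the general result.

**Theorem 3.4.** *Let $\Delta$ be a flexible arithmetic arrangement and let $b\in\{2,3,\ldots,\infty\}$. The kernel of every finite-dimensional representation of $G_b$, over any field, contains a non-abelian free group. In particular, neither $G_b$ nor any of its subgroups of finite index is linear.*

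*Proof.* Let $\rho$ be such a representation. By Proposition 3.2, we may apply Proposition 2.2 to $P=G_b$. So the subgroup $\langle x,\tau(mf)\rangle$ of $G_b$ has solvable image for some $m\geq1$. By Proposition 3.3, this subgroup contains a non-abelian free group $F$. Some term of the derived series of $F$ lies in $\ker\rho$, and this term is again free and non-abelian.

The last assertion follows, because a faithful representation of a subgroup of finite index induces a faithful representation of the whole group. ∎

## 4. Applications

It remains to check Condition 1.4 in the situations of Theorems A and B.

### 4.1. Polarized K3 surfaces

For $d\geq1$, set
$$N_d=U\oplus E_8(-1)^{\oplus2}\oplus\mathbb Za,\qquad a^2=-2d,\qquad\Lambda_d=U\oplus N_d.$$
Let $\Gamma_d\subset O^+(\Lambda_d)$ be the subgroup acting trivially on $\Lambda_d^\vee/\Lambda_d$. Let $\Delta_d$ be the set of vectors of square $-2$ in $\Lambda_d$. We use the following classical consequence of the global Torelli theorem and of the surjectivity of the period map.

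**Theorem 4.1** [11, Chapters 5–7]. *The period map identifies the analytic stack $\mathcal M_{2d}$ with $[\Omega^\circ/\Gamma_d]$, where $\Omega^\circ$ is the complement of the mirrors of $\Delta_d$.*

We take for $e$ a primitive isotropic vector of the first summand $U$, so that $N=N_d\otimes\mathbb Q$. The walls are then the hyperplanes orthogonal to the *roots* of $N_d$, that is, to its vectors of square $-2$. The Weyl group, generated by the reflections in the roots, acts transitively on the chambers [11, Chapter 8].

**Lemma 4.2.** *Let $u=\exp\nu(f,a)$ be an Eichler transformation with $f\in N_d$. Assume that every root orthogonal to $f$ is orthogonal to $a$. Then $u$ preserves a chamber.*

*Proof.* Consider the open set
$$D=\{\omega\in C\mid\omega^2>2(\omega\cdot f)^2\}.$$
It is non-empty, as one sees by adding a large multiple of $\pm f$ to a vector of $C$. It is invariant under $\exp(s\nu(f,a))$ for all real $s$.

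Suppose that $\omega\in D$ lies on the wall of a root $l$. The orthogonal projection of $f$ to the negative definite space $\omega^\perp$ has square $-(\omega\cdot f)^2/\omega^2$. The Cauchy–Schwarz inequality gives
$$(l\cdot f)^2\leq\frac{2(\omega\cdot f)^2}{\omega^2}<1.$$
Since $l\cdot f$ is an integer, it vanishes. By assumption $l\cdot a=0$, and so $\nu(f,a)(l)=0$. Thus every wall meeting $D$ is invariant under the one-parameter group $\exp(s\nu(f,a))$.

Now choose $\omega\in D$ lying on no wall. The path $s\mapsto\exp(s\nu(f,a))\,\omega$ meets no wall. Hence $\omega$ and $u\omega$ lie in the same chamber, and $u$ preserves this chamber because it permutes the walls. For the last point, note that we only apply the lemma with $a\in N_d$, in which case (3) shows that $u\in O(N_d)$; the vector $a$ of the statement is the one fixed in the definition of $N_d$. ∎

**Corollary 4.3.** *For $d\geq2$, the arrangement $\Delta_d$ is flexible. Consequently, $\pi_1(\mathcal M_{2d})$ and its quotients $G_b$ for $b\geq2$ are not linear.*

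*Proof.* The vector $(1,0,1)$ has square $-2$, and its mirror is not vertical.

Let $K_1=E_8^{\oplus2}$ and $K_2=D_{16}^+$ be the two positive definite even unimodular lattices of rank $16$. An indefinite even unimodular lattice is determined by its signature [16, Chapter V]. Hence there are two decompositions
$$N_d=U_j\oplus K_j(-1)\oplus\mathbb Za,\qquad U_j\cong U,\quad j=1,2.$$
Let $f_j$ be a primitive isotropic vector of $U_j$. A vector of $N_d$ orthogonal to $f_j$ has the form $\alpha f_j+y+\beta a$, with $y\in K_j(-1)$ and $\alpha,\beta\in\mathbb Z$. Its square is at most $-2d\beta^2$. Since $d\geq2$, it can be a root only if $\beta=0$, and it is then orthogonal to $a$.

By Lemma 4.2, each $u_j=\exp\nu(f_j,a)$ preserves a chamber $\mathcal A_j$. Choose $w$ in the Weyl group with $w\mathcal A_2=\mathcal A_1$. Then $u_1$ and $wu_2w^{-1}$ are Eichler transformations preserving $\mathcal A_1$, with centres $f_1$ and $wf_2$.

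These centres are not proportional. Otherwise the lattices
$$f_j^\perp/\mathbb Zf_j\cong K_j(-1)\oplus\mathbb Za,\qquad j=1,2,$$
would be isometric, whereas their root systems have types $E_8+E_8$ and $D_{16}$.

So Condition 1.4 holds, and we conclude with Theorems 3.4 and 4.1. ∎

**Remark 4.4.** For $d=1$, the vector $a$ is a root and the proof breaks down. In fact the Weyl group has finite index in $O(N_1)$ by Nikulin's classification [15], so Condition 1.4 fails at this cusp. We do not know whether $\pi_1(\mathcal M_2)$ is linear.

Note also that our polarizations are ample and need not be very ample. For $d=2$, we make no claim about the smaller open set of smooth quartic surfaces in $\mathbb P^3$.

### 4.2. A single Heegner divisor

Let $\Gamma(M)\subset O^+(\Lambda)$ denote the subgroup acting trivially on $\Lambda/M\Lambda$.

**Corollary 4.5.** *Assume that $\Lambda$ has signature $(2,n)$, $n\geq3$, and contains a totally isotropic sublattice of rank two. Let $\delta\in\Lambda$ have negative square. There is an integer $M_0$ such that, for all $M>M_0$ and all subgroups $\Gamma\subset\Gamma(M)$ of finite index, the arrangement $\Delta=\Gamma\delta$ is flexible. Consequently, the associated groups $G_b$ are not linear for $b\in\{2,3,\ldots,\infty\}$.*

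*Proof.* The isotropic vectors span $\Lambda\otimes\mathbb Q$. So we may choose an isotropic vector $e\in\Lambda$ with $M_0=|\langle\delta,e\rangle|\neq0$. For $M>M_0$ and $g\in\Gamma(M)$, we have
$$\langle g\delta,e\rangle\equiv\langle\delta,e\rangle\not\equiv0\pmod M.$$
Hence no mirror is vertical, and $C$ is the only chamber.

By Witt's theorem, $N$ is isotropic. It thus contains a hyperbolic plane, spanned by two isotropic vectors $f_1,f_2$. Since $n\geq3$, there is a non-zero vector $a\in N$ orthogonal to this plane, and $a^2<0$. The transformations $\exp\nu(f_1,a)$ and $\exp\nu(f_2,a)$ satisfy Condition 1.4, and Theorem 3.4 applies. ∎

For $n\geq5$, the required isotropic sublattice always exists, by Meyer's theorem [16, Chapter IV].

**Example 4.6.** Let $\Lambda=U^{\oplus2}\oplus\langle-2\rangle$. Then $\Omega$ is the Siegel space of genus two and $SO^+(\Lambda)\cong PSp_4(\mathbb Z)$. Remove the whole locus of products of elliptic curves. The resulting group $G$ is the mapping class group of genus two modulo its centre, which is linear by [4, 12]. So Theorem 3.4 needs some hypothesis on the arrangement.

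By Corollary 4.5, however, removing only one component of this locus from a congruence cover of large level gives a non-linear group.
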